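\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eo}{e_{orb}}
\newcommand{\Sing}{\operatorname{Sing}}

\begin{document}

\title[Algebraic Montgomery-Yang Problem]{Algebraic Montgomery-Yang Problem: arbitrary normal singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 14J17; Secondary 14E30, 14J26}

\keywords{Algebraic Montgomery-Yang Problem, $\Q$-homology projective plane,
non-quotient singularity, orbifold Bogomolov-Miyaoka-Yau inequality}


\begin{abstract}
The algebraic Montgomery-Yang problem, posed by Koll\'ar and settled through
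the work of Hwang--Keum and Jo--Park--Park, asserts that a projective surface
$S$ with quotient singularities and $b_2(S)=1$ has at most $3$ singular points
when its smooth locus $S^0$ is simply connected.

We show that no assumption on the singularities is needed: the same bound
holds for every normal surface. We also classify the normal surfaces with
$b_2(S)=1$, $H_1(S^0,\Z)=0$ and at least $4$ singular points. All of them are
affine-ruled, and $\pi_1(S^0)$ is either the icosahedral group or an infinite
polygonal group.
\end{abstract}

\maketitle

\section{Introduction}

A smooth circle action is called pseudofree if it has no fixed point and only
finitely many orbits with nontrivial isotropy. On the $3$-sphere there are at
most two such orbits, whereas Montgomery and Yang \cite{MY} showed that on
homotopy $7$-spheres there can be any number of them. The Montgomery-Yang
problem, as stated by Fintushel and Stern \cite{FS}, asks whether on the
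$5$-sphere there are at most three. The orbit space of such an action is a
$4$-orbifold with $b_2=1$ and simply connected smooth part, and Koll\'ar
\cite[Conjecture 30]{Kol08} conjectured the same bound for the number of
singular points of an algebraic surface of this kind.

By a \emph{$\Q$-homology projective plane} we mean a normal compact complex
surface $S$ with the Betti numbers of $\PP^2$. We do not require $S$ to be
projective. Its resolutions always are (Lemma \ref{top}), and so is $S$ itself
if its singularities are rational \cite{Art}. We write
$S^0=S\setminus\Sing(S)$.

Hwang and Keum proved Koll\'ar's conjecture when one of the quotient
singularities is non-cyclic \cite{HK2}, when $S$ is not rational \cite{HK3},
and when $-K_S$ is ample \cite{HK4}. Jo, Park and Park \cite{JPP1}, \cite{JPP2}
recently settled the remaining case by means of Donaldson's diagonalization
theorem. The combined result is the following.

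\begin{theorem}[\cite{HK2}, {\cite[Theorem 1.5]{JPP2}}]\label{known}
Let $S$ be a $\Q$-homology projective plane with quotient singularities such
that $H_1(S^0,\Z)=0$ and $|\Sing(S)|\ge4$. Then $S$ is a Brieskorn quotient
$\PP^2/I_m$, where $I_m\subset GL(2,\CC)$ is a group of icosahedral type
acting linearly on $\CC^2\subset\PP^2$. In particular
$\pi_1(S^0)\cong\mathfrak A_5$.
\end{theorem}

All these results concern quotient singularities. Once rational singularities
are allowed, a $\Q$-homology projective plane can have arbitrarily many
singular points \cite[Introduction]{HK1}. In this paper we prove that
Koll\'ar's bound nevertheless holds for all normal surfaces.

\begin{theorem}\label{main}
Let $S$ be a normal projective surface, or more generally a normal compact
complex surface, such that $b_2(S)=1$ and $\pi_1(S^0)=\{1\}$. Then
$|\Sing(S)|\le3$.
\end{theorem}

The singularities need not be log canonical, rational or $\Q$-Gorenstein. The
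bound is attained also by surfaces with a non-quotient singularity (Example
\ref{sharp}). The theorem has no counterpart for smooth $4$-manifolds. Indeed,
the link of $x^2+y^5+z^7=0$ bounds a contractible manifold \cite{AK}, and the
connected sum of $\PP^2$ with $n$ copies of this manifold is simply connected,
has $b_2=1$, and is bounded by $n$ links of singularities.

Theorem \ref{main} follows from a classification under the weaker condition
$H_1(S^0,\Z)=0$. We call $S$ \emph{affine-ruled} if $S^0$ has a Zariski open
subset isomorphic to the product of a curve with $\mathbb A^1$, and we put
$$\Gamma(m_1,\dots,m_r)=\langle x_1,\dots,x_r\mid
x_1^{m_1}=\dots=x_r^{m_r}=x_1\cdots x_r=1\rangle .$$

\begin{theorem}\label{class}
Let $S$ be a $\Q$-homology projective plane with $n\ge4$ singular points, of
any kind, such that $H_1(S^0,\Z)=0$. Then $S$ is affine-ruled. More precisely:
\begin{enumerate}
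\item Exactly $n-1$ of the singular points are cyclic quotient singularities.
\item A resolution of $S$ has a $\PP^1$-fibration over $\PP^1$ with $r\ge n-1$
singular fibres, each containing a unique $(-1)$-curve. The exceptional curves
of the resolution are one section and all other components of these fibres.
\item The multiplicities $m_1,\dots,m_r\ge2$ of the $(-1)$-curves in their
fibres are pairwise relatively prime, and
$\pi_1(S^0)\cong\Gamma(m_1,\dots,m_r)$.
\item If $\pi_1(S^0)$ is finite, then $\pi_1(S^0)\cong\mathfrak A_5$, $n=4$,
and the cyclic singularities have orders $2$, $3$, $5$.
\end{enumerate}
\end{theorem}

Every $n\ge4$ occurs (Example \ref{cones}). On the way we obtain a statement
with no condition on $H_1(S^0,\Z)$. Let $G_p$ be the local fundamental group
of $p$, so that $1/|G_p|=0$ if $p$ is not a quotient singularity.

\begin{theorem}\label{ineq}
Let $S$ be a $\Q$-homology projective plane with at least one non-quotient
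singularity. If $S$ is not affine-ruled, then
$$\sum_{p\in\Sing(S)}\Big(1-\frac1{|G_p|}\Big)<3,$$
and in particular $|\Sing(S)|\le4$.
\end{theorem}

By \cite{HK1} and \cite{Bel}, a $\Q$-homology projective plane with quotient
singularities has at most $4$ singular points, unless it is obtained from an
Enriques surface by contracting a configuration of type $3A_1+2A_3$. Thus, with
this exception, every $\Q$-homology projective plane with $5$ or more singular
points is affine-ruled. For affine $\Q$-homology planes, non-quotient
singularities were described by Palka \cite{Pal1}.

We use Theorem \ref{known} when all singularities are quotient singularities.
In the other case our proof is independent of it and uses no gauge theory. We
remove the non-quotient points from $S$ and study the resulting open surface
$U$. The difficult case is that of three further points of orders $2,3,5$,
where $\eo(U)=1/30$. We show that a curve $\CC^*\subset U$ would lead to a
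second one, and then to a pencil of log canonical divisors which cannot exist.
On the other hand, lowering the coefficient of one boundary curve towards
$2/3$ produces such a curve, except in a few cases that are excluded
numerically. The use of the Bogomolov-Miyaoka-Yau inequality to exclude
topologically contractible curves goes back to Miyanishi and Tsunoda \cite{MT}.
That the minimal model program with lowered boundary coefficients produces
curves $\CC^*$ is an idea from Palka's work on cuspidal curves \cite{Pal2}.

\medskip
All surfaces are defined over $\CC$. We use the cone, contraction and
abundance theorems for log canonical surface pairs, for which we refer to
\cite{Fuj}.

\section{Normal surfaces with $b_2=1$}

\subsection{}
A cyclic singularity $x$ of type $\frac1d(1,q)$ is resolved by a chain
$[n_1,\dots,n_l]$ of rational curves with self-intersection numbers
$-n_j\le-2$, where $d/q$ is the Hirzebruch-Jung continued fraction of the
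$n_j$. The order $d$ is the determinant of the chain. Determinants are always
taken in absolute value, and a smooth point has order $1$. Let
$qq'\equiv1\pmod d$ with $0<q'<d$, and put
$$\sigma_x=\sigma(d,q):=\sum_{j=1}^l(n_j-3)+\frac{q+q'}d .$$
The sums $\sum(n_j-3)$ for $d/q$ and for $d/(d-q)$ add up to $-2$, so
\begin{equation}\label{dual}
\sigma(d,d-q)=-\sigma(d,q).
\end{equation}
If $Y$ has quotient singularities and $\mu:X\to Y$ is its minimal resolution,
then $K_X=\mu^*K_Y-\sum_x\mathcal D_x$, where $\mathcal D_x$ is an effective
$\Q$-divisor supported on $\mu^{-1}(x)$. For a cyclic point,
\cite[Lemma 3.6]{HK1} gives
\begin{equation}\label{Dx}
l+\mathcal D_x^2=2\Big(1-\frac1d\Big)-\sigma_x .
\end{equation}

\subsection{}
We write $\#T$ for the number of irreducible components of a divisor $T$.

\begin{lemma}\label{top}
Let $S$ be a $\Q$-homology projective plane and $f:X\to S$ a resolution, not
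necessarily minimal, whose reduced exceptional divisor $T=\sum T_p$ has simple
normal crossings. Here $T_p=f^{-1}(p)$.
\begin{enumerate}
\item $X$ is projective, $p_g(X)=q(X)=0$, $\rho(X)=\#T+1$, and each $T_p$ is a
tree of rational curves.
\item Any two curves on $S$, possibly equal, have positive intersection number
in the sense of Mumford.
\item If $H_1(S^0,\Z)=0$, then the determinants of the $T_p$ are pairwise
relatively prime.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By duality $b_1(S^0)=b_3(S)=0$. Hence $b_1(X)=0$ and $X$ is K\"ahler. With
rational coefficients we have an exact sequence
$$0\to H^1(T)\to H^2(S)\to H^2(X)\to H^2(T)\to0,$$
so $1=b_1(T)+b_2(X)-\#T$. Since $T$ is negative definite,
$b_2(X)-\#T\ge2p_g(X)+1$. Thus $b_1(T)=p_g(X)=0$, and (1) follows.

(2) The orthogonal complement of $T$ in $H^2(X,\Q)$ is positive definite of
rank $1$. The pullbacks of curves lie in it and have positive degree with
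respect to an ample divisor, so they are positive multiples of one class.

(3) Let $R\subset H^2(X,\Z)$ be the lattice spanned by the components of $T$.
The group $H^3(X,T;\Z)\cong H_1(X\setminus T,\Z)$ vanishes, and
$H_2(X,T;\Z)\cong H^2(X\setminus T,\Z)$ is torsion free. So
$H^2(X,\Z)\to R^*$ is onto and $H^2(X,\Z)/R\cong\Z$. Hence $R^*/R$ is cyclic.
It is the direct sum of the discriminant groups of the $T_p$.
\end{proof}

\subsection{}
For a surface $V$ with quotient singularities, not necessarily compact, put
$$\eo(V):=e(V)-\sum_{x\in\Sing(V)}\Big(1-\frac1{|G_x|}\Big).$$
A curve $C\subset V$ is \emph{orbifold-smooth} at $x$ if its preimage in the
local uniformizing chart is smooth. In that case $x$ is cyclic, $C$ is smooth
at $x$, and, if $x$ is singular, the proper transform of $C$ meets the
exceptional chain once, transversally, in an end component.

We need two cases of the orbifold Bogomolov-Miyaoka-Yau inequality.

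\begin{theorem}[\cite{KNS}, \cite{Meg}, {\cite[Theorem 0.1]{Lan}}]\label{bmy}
Let $Y$ be a projective surface with quotient singularities and $D$ a reduced
divisor such that $(Y,D)$ is log canonical.
\begin{enumerate}
\item If $K_Y+D$ is nef, then $0\le(K_Y+D)^2\le3\eo(Y\setminus D)$.
\item Let $D$ be an orbifold-smooth rational curve, passing through singular
points of orders $d_1,\dots,d_k$. If $K_Y+\frac23D$ is nef, then
$$0\le\eo(Y\setminus D)+\frac13\Big(2-\sum_{i=1}^k\Big(1-\frac1{d_i}\Big)\Big).$$
\end{enumerate}
\end{theorem}

We also recall the adjunction formula \cite[\S3.3, \S4.1]{Kol13}. Let $Y$ be
as above, $\Delta$ an effective $\Q$-divisor, and $C$ an irreducible curve not
contained in its support, with normalization $\nu:\tilde C\to C$. Then
\begin{equation}\label{adj}
(K_Y+\Delta+C)C=2g(\tilde C)-2+\sum_{y\in\tilde C}c_y ,
\end{equation}
where the coefficients $c_y$ of the different have the following properties,
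with $x=\nu(y)$.
\begin{enumerate}
\item[(a)] If $C$ is orbifold-smooth at $x$ and $x$ has order $d\ge1$, then
$c_y=1-\frac1d+(\Delta C)_x$. Any other curve through $x$ has local
intersection number with $C$ in $\frac1d\Z_{>0}$, and is orbifold-smooth at
$x$ if this number is $\frac1d$.
\item[(b)] If $C$ is not orbifold-smooth at $x$, then $c_y\ge1$, and $c_y>1$
if $x$ lies on $\Delta$.
\item[(c)] If $(Y,\Delta+C)$ is log canonical at $x$, then $c_y\le1$.
\end{enumerate}

\subsection{}
In the rest of this section $S$ is a $\Q$-homology projective plane with at
least one non-quotient singularity, and $U\subset S$ is the complement of the
non-quotient singularities. Thus
\begin{equation}\label{eU}
\eo(U)=3-\sum_{p\in\Sing(S)}\Big(1-\frac1{|G_p|}\Big).
\end{equation}
An open set $V\subset U$ is \emph{admissible} if it is obtained from $U$ by
removing finitely many algebraic curves, possibly none. A \emph{completion} of
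$V$ is a log canonical pair $(Y,D)$, where $Y$ is a projective surface with
quotient singularities, $D$ is reduced and $Y\setminus D=V$. One obtains a
completion, which is even dlt, by resolving $S$ along $S\setminus V$. The
connected components of $D$ correspond to those of $S\setminus V$. By Lemma
\ref{top}(2), such a component is negative definite exactly when it corresponds
to a point of $S$, and every curve $C\subset Y$ with $C^2\le0$ meets $D$.

A \emph{line} in $V$ is a closed irreducible curve which is homeomorphic to
$\CC$ and contains at most one singular point of $V$. An \emph{annulus} in $V$
is a closed curve which is isomorphic to $\CC^*$ and contains no singular point
of $V$. Removing an annulus does not change $\eo$. Removing a line lowers it by
$1/|G_x|$ if the line contains the singular point $x$, and by $1$ otherwise.

\begin{lemma}\label{curves}
Let $(Y,D)$ be a completion of an admissible set $V$, and $C\not\subset D$ an
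irreducible curve meeting $D$. Put $\lambda=(K_Y+D+C)C$. If
$\lambda\le\frac15$, then one of the following holds.
\begin{enumerate}
\item $C\cap V$ is a line.
\item $C\cap V$ is an annulus, and $\lambda\ge0$.
\item $C\cap V\cong\CC$ is orbifold-smooth and contains exactly two singular
points of $V$. Either their orders are $2,2$ and $\lambda\ge0$, or their orders
are $2,3$ and $\lambda\ge\frac16$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply \eqref{adj} with $\Delta=D$. A point $y$ over $D$ has $c_y\ge1$. Hence
$g(\tilde C)=0$ and $\sum c_y=2+\lambda\le\frac{11}5$. A point $y$ over $V$ has
$c_y=0$ if both $C$ and $V$ are smooth at $\nu(y)$, and $c_y\ge\frac12$
otherwise. If two points lie over $D$, we get (2). If only one does, the other
coefficients add up to at most $\frac65$. If at most one of them is nonzero, we
get (1). Otherwise exactly two are nonzero, they are $\frac12,\frac12$ or
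$\frac12,\frac23$, and we get (3).
\end{proof}

\begin{lemma}\label{contract}
Let $(Y,D)$ be a completion of an admissible set $V$, and $C$ an irreducible
curve with $C^2<0$ and $(K_Y+D)C\le0$.
\begin{enumerate}
\item Either $C\subset D$, or $C\cap V$ is a line.
\item If $(K_Y+D)C<0$, then $C$ is not a connected component of $D$.
\item If $C$ is not a connected component of $D$, then contracting $C$ gives a
completion of $V\setminus C$, whose boundary has as many connected components
as $D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) follows from Lemma \ref{curves}, as $C$ meets $D$ and $\lambda<0$.

(2) Otherwise $C$ contracts to a log terminal point, that is, to a quotient
singularity or a smooth point. But a negative definite connected component of
$D$ contracts to a non-quotient singularity of $S$.

(3) We have $(K_Y+C)C<0$ if $C\subset D$, and $K_YC<0$ otherwise, so the
contraction theorem applies. The new pair is log canonical, and the image of
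$C$ lies on the new boundary, hence is a log terminal point of the new surface.
Finally, the closure of a line meets $D$ in only one point.
\end{proof}

\begin{lemma}\label{nonneg}
Suppose that $K_Y+D$ is pseudoeffective (resp.\ big) for one completion of $U$.
Then the same is true for every completion of every admissible set $V$, and
$\eo(V)\ge0$.
\end{lemma}

\begin{proof}
Let $(Y',D')$ be a completion of $V$, and choose a completion $(Y'',D'')$ of
$V$ dominating both $Y$ and $Y'$. Since $(Y,D)$ is log canonical,
$K_{Y''}+D''$ is the pullback of $K_Y+D$ plus an effective divisor. Pushing
forward to $Y'$ proves the first assertion. By Lemma \ref{contract}, the
minimal model program for $(Y',D')$ ends with a completion, with nef log
canonical divisor, of a set $V'$ obtained from $V$ by successively removing
lines. So $\eo(V)\ge\eo(V')\ge0$ by Theorem \ref{bmy}(1).
\end{proof}

\begin{lemma}\label{noether}
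Let $(Y,B)$ be a completion of $U$ such that $B$ is irreducible and
orbifold-smooth, and all singularities of $Y$ are cyclic. Then
$$(K_Y+B)^2=2\eo(U)-B^2+\sum_{x\in\Sing(Y)}\sigma_x .$$
\end{lemma}

\begin{proof}
By Lemma \ref{top}(1), $\rho(Y)=2$ and $e(Y)=4$. Noether's formula on the
minimal resolution and \eqref{Dx} give
$$K_Y^2=8-\sum_x(l_x+\mathcal D_x^2)=2\eo(Y)+\sum_x\sigma_x,$$
where $l_x$ is the length of the chain over $x$. By \eqref{adj},
$\eo(Y)=\eo(U)-(K_Y+B)B$. Now use $(K_Y+B)^2=K_Y^2+2(K_Y+B)B-B^2$.
\end{proof}

\subsection{}\label{standard}
Let $f:X\to S$ be minimal among the resolutions whose exceptional divisor $T$
has simple normal crossings. A component of $T$ is \emph{branching} if it meets
at least three others. All non-branching components have self-intersection
$\le-2$, so there is a branching component over each non-quotient point.
Contract all of $T$ except the branching components over the non-quotient
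points, and let $D$ be the image of the latter. We obtain the \emph{standard
completion} $(Y,D)$ of $U$. Its minimal resolution is $\mu:X\to Y$, and
$\rho(Y)=\#D+1$. If two components of $D$ meet, their intersection number is
$1/d$, where $d\ge1$ is the order of their unique common point. For a component
$B$ of $D$ we put
$$P:=K_Y+D,\qquad\delta_B:=PB,\qquad\varepsilon_B:=-B^2>0 .$$

Let $B$ lie over $p$, and let $\hat B\subset X$ be its proper transform. The
connected components of $T_p-\hat B$ are the \emph{branches} of $B$. A branch
is a \emph{twig} if it contains no branching component of $T$. Let $d_i$ be the
determinant of the $i$-th branch if it is a twig, and $d_i=\infty$ otherwise.
By \eqref{adj},
\begin{equation}\label{delta}
\delta_B=-2+\sum_i\Big(1-\frac1{d_i}\Big)\ge0 .
\end{equation}
Indeed, if this number were negative, $B$ would have exactly three branches,
all of them twigs, with $\sum1/d_i>1$, and $p$ would be a quotient singularity
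\cite{Bri}.

\section{Proof of Theorems \ref{main}, \ref{class} and \ref{ineq}}

We begin with affine-ruled surfaces. Their structure is well known
(cf.\ \cite{Miy}, \cite{DR}), and we include the argument for completeness.

\begin{lemma}\label{ruled}
An affine-ruled $\Q$-homology projective plane $S$ has a resolution
$f:X\to S$ with a $\PP^1$-fibration $X\to\PP^1$ with the following properties.
\begin{enumerate}
\item Each singular fibre $F_i$, $1\le i\le r$, has a unique $(-1)$-curve
$C_i$, of multiplicity $m_i\ge2$. The exceptional curves of $f$ are a section
$B$ and the components of the $F_i$ other than the $C_i$.
\item The singular points of $S$ other than $f(B)$ are cyclic. At most one of
them comes from each $F_i$, and its order divides $m_i$.
\item $\pi_1(S^0)\cong\Gamma(m_1,\dots,m_r)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The ruling extends to a $\PP^1$-fibration on a resolution $X$ whose
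exceptional divisor $T$ has simple normal crossings. The base is $\PP^1$ since
$q(X)=0$. A general fibre $F$ has $TF\le1$, hence $TF=1$ by Lemma \ref{top}(2).
So $T$ consists of a section $B$ and of components of fibres. A $(-1)$-curve of
$T$ lying in a fibre meets at most two other components of $T$, so after
contractions we may assume that there is no such curve. Each fibre has a
component outside $T$, because $T$ is negative definite. It has only one,
because $\rho(X)=\#T+1$. This component is the unique $(-1)$-curve if the fibre
is singular.

Such a fibre $F_i$ arises from the chain $[2,1,2]$ by a sequence of blow-ups,
each centered on the last $(-1)$-curve. In particular $m_i\ge2$, and the only
components of multiplicity $1$ are the two ends of the initial chain.

(2) By this description, the components of $F_i$ other than $C_i$ form at most
two connected sets. One of them meets $B$. The other one, if present, is a
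chain attached to $C_i$ at one end, and $m_i$ is the product of its determinant
and the multiplicity of its opposite end.

(3) Over the complement of $r$ points of $\PP^1$, the surface $X\setminus T$ is
a fibre bundle with fibre $\CC$. The fundamental group of this bundle is
$\langle x_1,\dots,x_r\mid x_1\cdots x_r=1\rangle$. Adding the smooth connected
curve $C_i\setminus T$ kills its meridian, which is conjugate to $x_i^{m_i}$.
\end{proof}

In the next two lemmas $S$ has a non-quotient singularity, and we use the
notation of \S\ref{standard}.

\begin{lemma}\label{negative}
If $P$ is not pseudoeffective, then either $S$ is affine-ruled, or $S$ has
exactly one non-quotient singularity and at most two other singular points.
\end{lemma}

\begin{proof}
Run the minimal model program on a dlt completion of $U$. By Lemmas
\ref{contract} and \ref{nonneg} it ends with a Mori fibre space $(Y',D')$,
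which is a dlt completion of an admissible set $V$. If the base is a curve,
then a general fibre $F\cong\PP^1$ has $1\le D'F<2$, and $S$ is affine-ruled.

Assume that $\rho(Y')=1$ and $-(K_{Y'}+D')$ is ample. Any two components of
$D'$ meet. Thus $D'$ is connected, and $S$ has exactly one non-quotient point.
By \eqref{adj}, either $D'$ has two components, which meet once and contain at
most one singular point of $Y'$ each, or $D'$ is irreducible and contains at
most three singular points.

Suppose that $D'$ is irreducible and contains three singular points. The
difference between the Picard number and the number of boundary components is
$1$ at the start of the program and $0$ at the end, so exactly one line has
been removed from $U$. A log del Pezzo surface of Picard number $1$ has at most
four singular points \cite[Theorem 1.1]{Bel}. Hence $V$ has at most one singular
point, and $U$ has at most two.

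In all other cases the preimage of $D'$ in the minimal resolution is a chain of
smooth rational curves which supports a divisor of positive self-intersection.
Contracting $(-1)$-curves in the chain, we reach a component with non-negative
self-intersection. After blow-ups we have a chain $E_1+\dots+E_l$ with $l\ge2$
and $E_j^2=0$ for some $j$. If $1<j<l$, an elementary transformation on $E_j$
changes $E_{j-1}^2$ and $E_{j+1}^2$ by $\pm1$ and $\mp1$, so we can arrange
that $E_{j-1}^2=0$. Repeating this, we make an end component a $0$-curve. It is
a fibre of a $\PP^1$-fibration whose general fibre meets the chain once. So $S$
is affine-ruled.
\end{proof}

\begin{lemma}\label{positive}
If $P$ is pseudoeffective, then $\eo(U)>0$.
\end{lemma}

\begin{proof}
Suppose not. By Lemma \ref{nonneg}, $\eo(U)=0$ and $U$ contains no line. A curve
$C$ with $PC<0$ would have $C^2<0$, which is impossible by Lemma
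\ref{contract}(1) and \eqref{delta}. So $P$ is nef, and $P^2=0$ by Theorem
\ref{bmy}(1).

There is a completion $(Y',D')$ of $U$ with a fibration over a curve such that
$(K_{Y'}+D')^2=0$ and $K_{Y'}+D'$ is numerically trivial on the fibres. If
$P\not\equiv0$, this holds for $(Y,D)$ by abundance. If $P\equiv0$, run the
minimal model program for $K_Y\equiv-D$. At each step the contracted curve lies
in the boundary, by Lemma \ref{contract}(1). It has positive intersection with
the boundary, so it is not a connected component of it. Thus we end with a Mori
fibre space $Y'$ which completes $U$, and its base is a curve because
$\rho(Y')=\#D'+1\ge2$.

A general fibre meets $D'$, so it is rational. As $D'$ is negative definite,
every fibre has a component outside $D'$. By Lemma \ref{contract}(1) its
self-intersection is not negative, so every fibre is irreducible. Therefore
$\rho(Y')=2$ and $D'=B$ is irreducible.

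Let $C$ be the support of a fibre. Then $(K_{Y'}+B+C)C=0$. By Lemma
\ref{curves}, $C\cap U$ is an annulus or a curve of type (3) with orders $2,2$,
and $c_y=1$ for each $y$ over $B$. By (a) and (b), both $B$ and $C$ are
orbifold-smooth at their common points. It follows that $B$ is orbifold-smooth,
that all singularities of $Y'$ are cyclic, and that $C$ is orbifold-smooth and
contains at most two of them. If it contains any, its preimage in the minimal
resolution is a fibre which is a chain with a unique $(-1)$-curve. Hence the
singular points on $C$ are of types $\frac1d(1,q)$ and $\frac1d(1,d-q)$. By
\eqref{dual}, $\sum\sigma_x=0$. Now Lemma \ref{noether} gives $B^2=0$, although
$B$ is negative definite.
\end{proof}

Theorem \ref{ineq} follows from Lemmas \ref{negative} and \ref{positive}
together with \eqref{eU}. The main step towards Theorem \ref{class} is the next
proposition, whose proof occupies Section 4.

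\begin{proposition}\label{key}
Let $S$ be a $\Q$-homology projective plane with $H_1(S^0,\Z)=0$ whose singular
points are three cyclic points of orders $2,3,5$ and one non-quotient point.
Then $P$ is not pseudoeffective.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{class}]
If $S$ has only quotient singularities, then $S\cong\PP^2/I_m$ by Theorem
\ref{known}. This surface is affine-ruled by the images of the lines through
the origin.

Let $S$ have a non-quotient singularity, and suppose that $S$ is not
affine-ruled. By Theorem \ref{ineq} there are exactly three other singular
points, and their local fundamental groups have orders $(2,2,m)$, $(2,3,3)$,
$(2,3,4)$ or $(2,3,5)$. A quotient singularity of order at most $5$ is cyclic,
so Lemma \ref{top}(3) leaves only $(2,3,5)$. Then Proposition \ref{key}
contradicts Lemma \ref{negative}.

Thus $S$ is affine-ruled, and Lemma \ref{ruled} applies with $r\ge n-1\ge3$.
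The section $B$ is then a branching component and the other exceptional curves
have self-intersection $\le-2$, so $f(B)$ is a non-cyclic singular point. This
proves (1) and (2). The abelianization of $\Gamma(m_1,\dots,m_r)$ has order
$m_1\cdots m_r/\operatorname{lcm}(m_1,\dots,m_r)$, which gives (3). For $r\ge3$
this group is finite only if $r=3$ and $\sum1/m_i>1$. As the $m_i$ are pairwise
relatively prime, it is then $\Gamma(2,3,5)\cong\mathfrak A_5$, and (4)
follows.
\end{proof}

If $S^0$ is simply connected, then $b_1(S)=b_3(S)=0$. Hence Theorem \ref{main}
follows from Theorem \ref{class}(4).

\begin{example}\label{cones}
Conversely, any negative definite configuration as in Theorem \ref{class}(2),
with pairwise relatively prime $m_i$, contracts to a $\Q$-homology projective
plane with $H_1(S^0,\Z)=0$. For instance, let $b\ge r\ge3$, and let $B$ be the
negative section of the Hirzebruch surface $\mathbb F_b$. Blowing up away from
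$B$, turn $r$ fibres into the chains $[m_i,1,2,\dots,2]$, with $B$ meeting the
first curve. The resulting surface has singular points of types
$A_{m_1-1},\dots,A_{m_r-1}$ and one more rational singularity. In particular it
is projective.
\end{example}

\begin{example}\label{sharp}
In the same way, turn two fibres of $\mathbb F_2$ into the chains $[2,1,2]$ and
$[3,1,2,2]$. Blow up a general point of the $(-1)$-curve of the second chain,
and call the exceptional curve $A$. Then blow up twice more, each time at the
point where $A$ meets the rest of the fibre. The two $(-1)$-curves now have
multiplicities $2$ and $9$, so $\pi_1(S^0)\cong\Gamma(2,9)=\{1\}$. The surface
$S$ is projective and has three singular points. Two are of types
$\frac12(1,1)$ and $\frac13(1,1)$. The third has a central $(-3)$-curve and
twigs $[2]$, $[2,2]$, $[3,2,2]$ of determinants $2,3,7$, so it is rational but
not log canonical.
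\end{example}

\section{Proof of Proposition \ref{key}}

Let $p_2,p_3,p_5$ be the cyclic points, indexed by their orders, and let $p$ be
the non-quotient point. Then $U=S\setminus\{p\}$ and $\eo(U)=\frac1{30}$. Let
$(Y,D)$ be the standard completion, and suppose that $P=K_Y+D$ is
pseudoeffective. Removing a line from an admissible set lowers $\eo$ by at
least $\frac15$. So Lemma \ref{nonneg} shows that
\begin{equation}\label{noline}
\text{an admissible set $V$ with $\eo(V)=\tfrac1{30}$ contains no line.}
\end{equation}

\begin{lemma}\label{ample}
Let $B$ be a component of $D$.
\begin{enumerate}
\item If $D\ne B$, then either $\delta_B\ge\frac3{10}$, or $\delta_B=\frac16$
and $B$ has exactly three branches, two of which are twigs of determinants $2$
and $3$.
\item If $D=B$, then either $\delta_B>\frac1{10}$, or $B$ has exactly three
twigs, of determinants $2,3,d$ with $d\in\{7,11,13\}$.
\item $P$ is ample and $P^2\le\frac1{10}$.
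\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{top}(3), the determinant of $T_p$ is prime to $30$. Expanding it
at $\hat B$, we see that it is divisible by every common divisor of the
determinants of two twigs of $B$. So no two of these have a common factor $2$,
$3$ or $5$. We now use \eqref{delta}.

(1) Some branch is not a twig. If there are exactly two more branches and both
are twigs, then $\delta_B=1-\frac1{d_1}-\frac1{d_2}$, where the pairs $(2,2)$,
$(2,4)$, $(3,3)$ are excluded. In all other cases $\delta_B\ge\frac12$.

(2) With four or more twigs, $\delta_B\ge\frac12$. Suppose that there are three,
with $d_1\le d_2\le d_3$ and $\frac9{10}\le\sum1/d_i\le1$. If $d_1\ge3$, the
sum is at most $\frac13+\frac14+\frac14<\frac9{10}$. If $d_1=2$ and $d_2\ge5$,
it is at most $\frac12+\frac15+\frac17<\frac9{10}$. So $(d_1,d_2)=(2,3)$, and
$d_3$ is prime to $6$ with $6\le d_3\le15$.

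(3) By (1) and (2), $P$ is positive on all components of $D$. By Lemma
\ref{contract}(1) and \eqref{noline}, it is positive on every curve of negative
self-intersection. In particular $P$ is nef. If $P^2=0$, then a multiple of $P$
defines a fibration, by abundance. A fibre component $C$ through $p_2$ meets
$D$ and satisfies $(P+C)C\le0$, and none of the cases of Lemma \ref{curves} is
possible for it. So $P^2>0$, and $P$ is ample by the Hodge index theorem and
Nakai's criterion. The bound on $P^2$ is Theorem \ref{bmy}(1).
\end{proof}

\begin{lemma}\label{noannulus}
$U$ contains no annulus.
\end{lemma}

\begin{proof}
Put $V_0=U$. Suppose that for some $k\ge1$ we are given sets
$V_i=V_{i-1}\setminus A_i$, $1\le i\le k$, where $A_i$ is an annulus in
$V_{i-1}$. Then $V_k$ is admissible, contains $p_2,p_3,p_5$, and has
$\eo(V_k)=\frac1{30}$.

The set $S\setminus V_k$ is connected and contains a curve. So the boundary of
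a completion of $V_k$ is connected and not negative definite. Its log canonical
divisor is big, by Lemmas \ref{nonneg} and \ref{ample}(3). Contract
successively the curves of negative self-intersection on which this divisor is
not positive. By Lemma \ref{contract} and \eqref{noline}, we obtain a
completion $(Z,\Delta)$ of $V_k$ such that $Q:=K_Z+\Delta$ is ample. By Theorem
\ref{bmy}(1), $Q^2\le\frac1{10}$.

Let $X'$ be a common resolution of $S$ and $Z$ on which the reduced preimage
$\Delta'$ of $\Delta$ has simple normal crossings. The components of $\Delta'$
are rational. Its dual graph has $k$ independent cycles, since both ends of
$A_i$ are attached to the connected set $S\setminus V_{i-1}$. As
$H^1(X',K_{X'})=0$, we get
\begin{equation}\label{h0}
h^0(Z,Q)\ge h^0(X',K_{X'}+\Delta')\ge h^0(\Delta',\omega_{\Delta'})=k .
\end{equation}

\medskip\noindent
{\bf Claim.} Let $G\in|Q|$. Then $p_2\notin G$, and every component of $G$
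meets $V_k$ in an annulus.

\medskip
First let $B$ be a component of $\Delta$, and apply \eqref{adj} to $B$ and
$\Delta-B$. Each $c_y$ is equal to $1$ or of the form $1-\frac1d$. At least one
is equal to $1$, for otherwise $\Delta=B$ would be orbifold-smooth and $\Delta'$
would be a tree. Thus $QB=-1+\sum(1-\frac1{d_i})$ with $2\le d_i\le\infty$. A
positive number of this form is at least $\frac16$.

Now let $C$ be a component of $G$. Then $QC\le QG=Q^2\le\frac1{10}$, so
$C\not\subset\Delta$. The curve $C$ meets $\Delta$, because every curve on $S$
meets the closure of $A_1$. By the Hodge index theorem
$C^2\le(QC)^2/Q^2\le QC$, so
$$(Q+C)C\le2\,QC\le\tfrac15 .$$
By Lemma \ref{curves} and \eqref{noline}, either $C\cap V_k$ is an annulus, or
$C$ passes through $p_2$ and $p_3$, is orbifold-smooth there, and has
$QC\ge\frac1{12}$. Suppose that $G$ has a component $C$ of the second kind.
Since $\frac2{12}>\frac1{10}$, it is the only one, and it has multiplicity $1$.
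So $G=C$ near $p_2$. An orbifold-smooth curve through a singular point is not
Cartier there, whereas $Q$ is Cartier at the $A_1$-point $p_2$. This
contradiction proves the claim.

\medskip
If $U$ contains an annulus $A_1$, then \eqref{h0} and the claim for $k=1$ give
an annulus $A_2\subset V_1$. For $k=2$ we have $h^0(Z,Q)\ge2$. As $Q$ is Cartier
at $p_2$, some member of $|Q|$ passes through $p_2$. This contradicts the
claim.
\end{proof}

\begin{lemma}\label{threshold}
Let $B$ be a component of $D$ such that $P-\frac13B$ is not nef. Then there are
a number $0<\beta<\frac13$ and a component $B'\ne B$ of $D$ such that
$P-\beta B$ is nef and $\delta_{B'}=\beta\,BB'$.
\end{lemma}

\begin{proof}
Let $\beta\in(0,\frac13)$ be the largest number such that $P-\beta B$ is nef,
and put $\Delta=D-\beta B$. By the cone theorem for $(Y,D-\frac13B)$, the
number $\beta$ is rational, and there is a contractible extremal ray, spanned
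by an irreducible curve $C$, with $(K_Y+\Delta)C=0$. Note that $BC=PC/\beta>0$,
so $C\ne B$.

Recall that $\rho(Y)\ge2$. If the ray defines a fibration with general fibre
$F\cong\PP^1$, then $PF>0$ gives $DF\ge3$, and $2=\Delta F\ge3(1-\beta)>2$,
which is absurd. So $C^2<0$. It remains to show that $C\subset D$.

Suppose not. By \eqref{adj}, $C$ is rational and $\sum c_y<2$. Call a point $y$
over $D$ \emph{simple} if $Y$ and $C$ are smooth at $x=\nu(y)$ and
$(DC)_x=(BC)_x=1$. A simple point has $c_y=1-\beta>\frac23$. By (a) and (b),
any other point over $D$ has $c_y\ge1-\frac\beta2>\frac56$. In particular one
or two points lie over $D$. The proper transform $\hat C\subset X$ has
$\hat C^2<0$, so
\begin{equation}\label{KC}
-\Delta C=K_YC=K_X\hat C+\sum_x\mathcal D_x\hat C\ge K_X\hat C\ge-1 .
\end{equation}

Assume that two points lie over $D$. By Lemma \ref{noannulus}, some point over
$U$ has $c_y\ge\frac12$. Since $\frac12+\frac23+\frac56=2$, both points over
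$D$ are simple. Then $\Delta C=2(1-\beta)>1$, contrary to \eqref{KC}.

Assume that one point lies over $D$. By \eqref{noline}, at least two points
over $U$ have $c_y\ne0$, and these coefficients add up to less than $\frac43$.
So they are $\frac12,\frac23$ or $\frac12,\frac45$. That is, $C$ passes through
$p_2$ and through one of $p_3,p_5$, and is orbifold-smooth there. The point
over $D$ has $c_y<\frac56$, so it is simple and $\Delta C=1-\beta$. By
\eqref{KC}, $\hat C$ is a $(-1)$-curve and $\beta=\sum_x\mathcal D_x\hat C$.
The curve $\hat C$ meets the $(-2)$-curve over $p_2$ and a curve $E$ over $p_3$
or $p_5$. These three curves form a negative definite chain, because $C^2<0$.
So $E^2\le-3$. The equation $\sum_x\mathcal D_xE=2+E^2$ shows that the
coefficient of $E$ in $\sum_x\mathcal D_x$ is at least $1+2/E^2\ge\frac13$.
Hence $\beta\ge\frac13$, a contradiction.
\end{proof}

We now derive a contradiction in each of two cases. For any number $t$,
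\begin{equation}\label{square}
(P-tB)^2=P^2-2t\delta_B-t^2\varepsilon_B .
\end{equation}

\subsection{Case 1: $D$ is reducible}
Let $B$ be any component of $D$. Since $\delta_B\ge\frac16$, we have
$(P-\frac13B)^2<\frac1{10}-\frac19<0$. So Lemma \ref{threshold} gives $\beta$
and $B'$ with $\beta\,BB'=\delta_{B'}\ge\frac16$. As $\beta<\frac13$ and $BB'$
is the reciprocal of an integer, $BB'=1$ and $\beta\ge\frac16$. Thus
$P-\frac16B$ is nef, and \eqref{square} gives
\begin{equation}\label{sixth}
\frac{\delta_B}3+\frac{\varepsilon_B}{36}\le P^2\le\frac1{10}.
\end{equation}
Hence $\delta_B<\frac3{10}$. By Lemma \ref{ample}(1), every component of $D$
has $\delta_B=\frac16$, two twigs of determinants $2$ and $3$, and just one
other branch. It follows that $D=B+B'$.

Since $D$ is negative definite, $\varepsilon_B\varepsilon_{B'}>1$, and we may
assume that $\varepsilon_B>1$. Then \eqref{sixth} gives
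$\frac1{12}<P^2\le\frac1{10}$, so $15P^2$ is not an integer.

On the other hand, let $E,E'$ be the two twigs of determinant $2$, and put
$L=K_X+\hat B+\hat B'$. Then $\mu^*P=L+\frac12(E+E')+M$, where $M$ is supported
over points of orders $3$ and $5$, so that $15M$ is integral. As $LE=LE'=1$,
$$P^2=L\,\mu^*P=L^2+1+LM\in\tfrac1{15}\Z ,$$
a contradiction.

\subsection{Case 2: $D=B$ is irreducible}
Write $\delta=\delta_B$ and $\varepsilon=\varepsilon_B$. By Lemma
\ref{threshold}, $P-\frac13B=K_Y+\frac23B$ is nef. Theorem \ref{bmy}(2) gives
$\frac1{30}-\frac\delta3\ge0$, that is, $\delta\le\frac1{10}$. By Lemma
\ref{ample}(2), $B$ has three twigs. Their continued fractions, read starting
from $\hat B$, are $2/1$, $3/a$, $d/q$ with $d\in\{7,11,13\}$. Thus
\begin{equation}\label{eps}
\delta=\frac16-\frac1d,\qquad
\varepsilon=-\hat B^2-\frac12-\frac a3-\frac qd .
\end{equation}
By \eqref{square} and Lemma \ref{noether},
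\begin{equation}\label{third}
\frac{2\delta}3+\frac\varepsilon9\le P^2\le\frac1{10},\qquad
P^2=\frac1{15}+\varepsilon+\tau+\sigma(d,q),
\end{equation}
where $\tau=\sigma(3,a)+\sigma_{p_3}+\sigma_{p_5}$. Here we used
$\sigma(2,1)=0$. The other values of $\sigma$ that we need are given by
\eqref{dual} and the following list.
$$
\renewcommand\arraystretch{1.5}
\begin{array}{|c|c|c|c|c|c|c|c|c|c|c|c|c|}
\hline
\text{order}&3&5&5&7&7&11&11&11&13&13&13&13\\
\hline
q&1&1&2,3&1&2,4&1&2,6&3,4&1&2,7&3,9&5,8\\
\hline
\sigma&\frac23&\frac{12}5&0&\frac{30}7&\frac67&\frac{90}{11}&\frac{30}{11}&
\frac{18}{11}&\frac{132}{13}&\frac{48}{13}&\frac{12}{13}&0\\
\hline
\end{array}
$$
In particular,
$$\tau\in\Big\{0,\pm\frac{12}5,\frac43,-\frac{16}{15},\frac{56}{15}\Big\}
\ \text{ if }a=1,\qquad
\tau\in\Big\{0,\pm\frac{12}5,-\frac43,\frac{16}{15},-\frac{56}{15}\Big\}
\ \text{ if }a=2 .$$

From \eqref{third} we get $0<\varepsilon\le9P^2-6\delta<1$, and then
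$$\frac2{15}-\frac6d\le6\delta-8P^2-\frac1{15}\le\tau+\sigma(d,q)<\frac1{30}.$$
The solutions $(d,q,\tau,a)$ of these inequalities are listed in Table
\ref{cases}. Since $0<\varepsilon<1$ and $\hat B^2$ is an integer, \eqref{eps}
determines $\varepsilon$ in each case, and then \eqref{third} determines $P^2$.
The table records the integers $m=6d\varepsilon$ and $N=30dP^2$.

\begin{table}[ht]
\caption{}\label{cases}
\renewcommand\arraystretch{1.3}
$$
\begin{array}{|c|c|c|c|c|c|}
\hline
d&q&\tau&a&m&N\\
\hline
7&2,\ 4&-16/15&1&37,\ 25&155,\ 95\\
7&2,\ 4&-4/3&2&23,\ 11&29,\ -31\\
7&6&56/15&1&13&-37\\
\hline
11&7,\ 8&4/3&1&35,\ 29&97,\ 67\\
11&5,\ 9&12/5&1&47,\ 23&149,\ 29\\
11&5,\ 9&12/5&2&25,\ 1&39,\ -81\\
\hline
13&2,\ 7&-56/15&2&53,\ 23&275,\ 125\\
13&3,\ 9&-16/15&1&73,\ 37&335,\ 155\\
13&5,\ 8&0&1&61,\ 43&331,\ 241\\
13&5,\ 8&0&2&35,\ 17&201,\ 111\\
\hline
\end{array}
$$
\end{table}

In terms of $m$ and $N$, the inequalities in \eqref{third} read
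$$\frac{10}3(d-6)+\frac59m\le N\le3d .$$
The only entry with $0<N\le3d$ is $(d,m,N)=(11,23,29)$, and for it the left-hand
side is $\frac{265}9>29$. So Case 2 does not occur either, and Proposition
\ref{key} is proved.\qed

\end{document}
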